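\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem*{MainTheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{Remark}[Proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\wt}{\widetilde}
\newcommand{\an}{\mathrm{an}}

\begin{document}

\title{$p$-adic uniformization by lattices in unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

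\begin{abstract}
For every $d\geq 2$ and every prime $p>2d+1$ we construct a smooth projective variety of
dimension $d$ over a $p$-adic field whose Berkovich space retracts onto a compact quotient of
a thick Bruhat--Tits building of type $\wt C_d$. It is obtained by lifting the supersingular
locus of a unitary Shimura variety to characteristic zero.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a finite extension of $\Q_p$ and let $\Omega\subset\P^d_K$ be Drinfeld's upper half
space \cite{Dr}. If $\Gamma\subset{\rm PGL}_{d+1}(K)$ is a torsion-free cocompact lattice, then
$$X=\Gamma\backslash\Omega$$
is a smooth projective variety. This is due to Mumford \cite{M2} for $d=1$ and to Mustafin
\cite{Mu} and Kurihara \cite{Ku} in general. The Berkovich space $X^\an_{\C_p}$ retracts onto
$\Gamma\backslash\Delta$, where $\Delta$ is the Bruhat--Tits building of ${\rm PGL}_{d+1}(K)$.
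So it is aspherical with fundamental group $\Gamma$.

These buildings have type $\wt A_d$, and it is an old problem to find such varieties for the
buildings of other groups. Van der Put and Voskuil \cite{PV} replaced $\Omega$ by open subspaces
of other flag varieties. In certain cases they obtain proper quotients, but these need not be
algebraic. Quotients of other buildings also occur in the theory of Shimura varieties, where they
describe how the components of the supersingular locus meet \cite{V,VW}. However, what is
uniformized in that situation \cite{RZ} is only the tube of the supersingular locus, which is not
proper. To our knowledge, no smooth projective variety over a $p$-adic field was known whose
Berkovich space has the homotopy type of a compact quotient of an irreducible thick Euclidean
building of dimension $\geq 2$ and of type different from $\wt A$.

We show that such varieties exist in every dimension. Let $d\geq2$ and $n=2d+1$. Denote by
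${\rm SU}_n$ the special unitary group of the unramified quadratic extension of $\Q_p$. From now
on $\Delta$ is the building of this group. It is thick and of type $\wt C_d$.

\begin{MainTheorem}
Let $p>n$. There are a torsion-free cocompact lattice $\Gamma\subset{\rm SU}_n(\Q_p)$ and a
smooth projective geometrically connected variety $X$ of dimension $d$ over a finite extension
of $\Q_p$ with the following properties.

i) The space $X^\an_{\C_p}$ has a strong deformation retraction onto a subspace homeomorphic to
$\Gamma\backslash\Delta$. In particular, it is the quotient of a contractible analytic space by a
free and discrete action of $\Gamma$.

ii) The variety $X$ is defined over a number field. It is a complete intersection in a connected
component of a compact unitary Shimura variety of dimension $2d$, and all abelian varieties
parametrized by $X(\C_p)$ have supersingular reduction.
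\end{MainTheorem}

We do not claim that the action of $\Gamma$ on the universal covering extends to
${\rm SU}_n(\Q_p)$. Buildings of types other than $\wt A$ and $\wt C$ are not treated here.

The starting point is that the supersingular locus is a \emph{global} complete intersection. It is
cut out by $d$ successive Hasse invariants, each of which is a priori defined only on the zero
scheme of its predecessors. Usually one has to raise such invariants to a high power in order to
extend them, cf.\ \cite{GK}, and this would destroy our control of the reduction. But their
weights $p^{2h}-1$ grow so fast that they extend and lift to characteristic zero as they are. The
variety $X$ is defined by a small perturbation of these lifts.

The paper has three sections. In the first one we find local normal forms for the Hasse
invariants. Their construction is modelled on Ogus' treatment of the height strata for K3 surfaces
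\cite{Og}. We also prove a lemma, in the spirit of the close local fields of Krasner and Deligne
\cite{De}, which carries semistable models from equal to mixed characteristic. In the second
section we lift the Hasse invariants and make them monomial by a blow-up of the kind considered in
\cite{DP}. In the last section we compute a semistable model of the perturbed equations by toroidal
methods, as is customary in tropical geometry, cf.\ \cite{HK}.

\medskip
{\it Notation:} We write $\F$ for an algebraic closure of $\F_p$ and $W$ for its ring of Witt
vectors. The Frobenius pull-back of a vector bundle $H$ is $H^{(p)}$. A pairing
$\beta:H\otimes H^{(p)}\to\cO$ is regarded as a form $\beta(x,y)$ which is linear in $x$ and
$p$-linear in $y$. Numerical equivalence is denoted by $\equiv$.

A flat projective scheme over a complete discrete valuation ring with residue field $\F$ is called
strictly semistable if it is regular and its special fibre is a reduced divisor with strict normal
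crossings. Its dual complex has one simplex for each connected component of each intersection of
irreducible components of the special fibre.

Two sequences of functions $(f_h)$ and $(f'_h)$ are called \emph{equivalent} if
$f'_h=\sum_{i\leq h}c_{hi}f_i$ for functions $c_{hi}$ such that all $c_{hh}$ are units.

\section{Some preparations}

On $\A^{2r}_\F$ we consider the form $\langle x,y\rangle=\sum x_iy_i^p$ and the map $\tau$ which
raises all coordinates to the power $p^2$. Then $\langle\tau x,y\rangle=\langle y,x\rangle^p$. By
an \emph{isotropic subspace} we always mean a $\tau$-stable subspace on which the form vanishes.
These are the totally isotropic subspaces of the hermitian space $\F_{p^2}^{2r}$. The maximal ones
have dimension $r$, and every isotropic subspace is an intersection of maximal ones. Put
$$\varphi_h(v)=\langle v,\tau^{h-1}v\rangle=\sum_iv_i^{1+p^{2h-1}},\qquad h\geq1 .$$
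We note that
\begin{equation}\label{gram}
\langle\tau^av,\tau^bv\rangle\ \text{ is a power of }\
\begin{cases}\varphi_{b-a+1}(v)&\text{if }a\leq b,\\ \varphi_{a-b}(v)&\text{if }a>b.\end{cases}
\end{equation}

\begin{Lemma}\label{cone}
i) The zero set of $\varphi_1,\ldots,\varphi_r$ is the union of the maximal isotropic subspaces.
In particular, these polynomials form a regular sequence.

ii) If $\varphi_1,\ldots,\varphi_h$ vanish at $v$ and their differentials are dependent at $v$,
then $v$ lies in an isotropic subspace of dimension $<h$.

iii) For $h<r$ the zero set of $\varphi_1,\ldots,\varphi_h$ in $\P^{2r-1}$ is irreducible.
\end{Lemma}

\begin{proof}
Suppose that $\varphi_1,\ldots,\varphi_h$ vanish at $v$, and let $U$ be the span of
$v,\ldots,\tau^{h-1}v$. By (\ref{gram}) we have $\langle U+\F\tau^hv,U\rangle=0$. If $\dim U<h$,
then $U$ is $\tau$-stable. This gives ii), since $d\varphi_i=\langle dv,\tau^{i-1}v\rangle$. If
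$\dim U=h=r$, then $U$ is its own annihilator. Hence $\tau^rv\in U$, and i) follows. The scheme in
iii) is a complete intersection of positive dimension, so it is connected. By ii) its singular
locus has codimension at least $2r-2h+1\geq 3$. Thus it is normal and therefore irreducible.
\end{proof}

Let $T$ be a smooth $\F$-scheme. A \emph{unitary datum} of rank $2r+1$ on $T$ consists of a vector
bundle $H$ of this rank with a connection $\nabla$, a line subbundle $L\subset H$ and a horizontal
pairing $\beta:H\otimes(H/L)^{(p)}\to\cO_T$, such that the two maps
$$H\to((H/L)^{(p)})^\vee\qquad\text{and}\qquad {\rm Tan}_T\to\mathcal Hom(L,H/L)$$
induced by $\beta$ and $\nabla$ are surjective. Here Frobenius pull-backs carry their canonical
connection. The kernel of the first map is a horizontal line subbundle $C\subset H$.

We attach to such a datum closed subschemes $T=Y_0\supset Y_1\supset\cdots\supset Y_r$, together
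with vector bundles $E_h$ of rank $h$ on $Y_{h-1}$ and maps $E_h\to H$. Let $E_0=0$ and $E_1=C$.
If $E_h$ is given, we let $Y_h\subset Y_{h-1}$ be the closed subscheme on which $\beta(L,E_h)=0$.
On $Y_h$ the rule $e\mapsto\beta(\,\cdot\,,e)$ defines a linear map $E_h^{(p)}\to(H/L)^\vee$. Its
Frobenius pull-back is a map $E_h^{(p^2)}\to H/C$, and we set
$$E_{h+1}=H\times_{H/C}E_h^{(p^2)}.$$
By induction $E_h$ is the preimage of $E_{h-1}^{(p^2)}$ in $E_{h+1}$, and
$E_h/E_{h-1}\cong C^{\otimes p^{2h-2}}$. Hence $Y_h$ is the zero scheme of a section
\begin{equation}\label{hasse}
f_h\in H^0\big(Y_{h-1},L^{-1}\otimes C^{\otimes(-p^{2h-1})}\big),
\end{equation}
which we call the $h$-th Hasse invariant.

There is a standard datum on $\A^{2r}$. Let $v$ be the coordinate vector and let
$H=\cO e_0\oplus\cO^{2r}$ with the trivial connection. Put
\begin{equation}\label{standard}
L=\cO\cdot(e_0+v),\qquad\beta(x_0e_0+x,\,y_0e_0+y)=\langle x,y-y_0v\rangle .
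\end{equation}
We have $C=\cO e_0$ and $e_0\equiv-v$ modulo $L$. The identity
$\langle y,w\rangle^p=\langle\tau w,y\rangle$ shows inductively that $E_h$ has a basis which maps
to $e_0,\tau v,\ldots,\tau^{h-1}v$, and that $Y_h$ is defined by $\varphi_1,\ldots,\varphi_h$.

\begin{Lemma}\label{versal}
Every closed point $z\in T$ has an \'etale neighbourhood with a smooth morphism $v$ to $\A^{2r}$
such that $(H,L,\beta)$ is the pull-back of the triple (\ref{standard}).
\end{Lemma}

\begin{proof}
Near $z$ choose a subbundle $H'\subset H$ complementary to both $C$ and $L$. The restriction of
$\beta$ to $H'$ is perfect. By Lang's theorem it has an orthonormal basis $e_1,\ldots,e_{2r}$
\'etale locally. Let $e_0$ generate $C$. Then $L$ has a generator $e_0+v$ with $v\in H'$, and
$\beta$ has the form (\ref{standard}).

The classes of $e_1,\ldots,e_{2r}$ in $H/C$ are dual to a horizontal basis of $(H/L)^{(p)}$, so
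they are horizontal. Thus $\nabla(e_0+v)=\theta e_0+dv$ for some $1$-form $\theta$. Multiplying
$e_0$ by a unit $u$ replaces $v$ by $uv$ and $\theta$ by $\theta+du/u$. So we may assume that
$\theta$ vanishes at $z$. Then the map ${\rm Tan}_T\to\mathcal Hom(L,H/L)$ equals $dv$ at $z$, and
$v$ is smooth there.
\end{proof}

For $0\leq j\leq r$ we consider on $\A^j\times\A^{2r-2j}$, with coordinates $(y,v)$, the sequence
of homogeneous polynomials
\begin{equation}\label{psi}
(\psi_1,\ldots,\psi_r)=(y_1,\ldots,y_j,\varphi_1(v),\ldots,\varphi_{r-j}(v)).
\end{equation}

\begin{Proposition}\label{normalform}
Let $z\in Y_r$ be a closed point and let $j$ be the rank of $E_r\to H/L$ at $z$. Then $z$ has an
\'etale neighbourhood with a smooth morphism to $\A^j\times\A^{2r-2j}$ which sends $z$ to $0$ and
such that, for all $h$, the subscheme $Y_h$ is defined by $\psi_1,\ldots,\psi_h$.
\end{Proposition}

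\begin{proof}
In a chart as in Lemma \ref{versal}, the number $j$ is the dimension of the span of all
$\tau^iv(z)$. So $v,\ldots,\tau^{j-1}v$ are independent near $z$. Hence, near $z$, the scheme $Y_j$
is smooth of codimension $j$, and $E_j\to H/L$ and $E_{j+1}\to H$ are inclusions of subbundles
on $Y_j$. We work on $Y_j$ and put
$$N=\{x\in H\mid\beta(x,E_j)=0\},\qquad H^\flat=N/E_j .$$
The subbundle $N$ has corank $j$ and contains $L$. By (\ref{gram}) it contains the image of
$E_{h+1}$ over $Y_h$ for every $h\geq j$. In particular $H^\flat$ is defined, and $L$ is a subbundle
of it. We have $\beta(E_{j+1},N)=0$ by the definition of $E_{j+1}$. Comparing ranks, we see that
$E_{j+1}$ is the whole left annihilator of $N$. So $\beta$ induces a surjection
$H^\flat\to((H^\flat/L)^{(p)})^\vee$ with kernel $E_{j+1}/E_j$.

The subbundles $N$ and $E_j$ are horizontal, being the annihilator and the preimage of Frobenius
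pull-backs. A tangent vector of $T$ at a point of $Y_j$ is tangent to $Y_j$ if and only if its image
in $\mathcal Hom(L,H/L)$ lies in $\mathcal Hom(L,N/L)$. Thus $H^\flat$ is a unitary datum of rank
$2(r-j)+1$ on $Y_j$.

Its bundles and subschemes are $E^\flat_i=E_{j+i}/E_j$ and $Y^\flat_i=Y_{j+i}$. Indeed, if this
holds for $i$, then the natural map $E_{j+i+1}/E_j\to E^\flat_{i+1}$ is a morphism of extensions of
$(E_{j+i}/E_j)^{(p^2)}$ by $E_{j+1}/E_j$. At the point $z$ we have $L\subset E_{j+1}$, so that
$L=E_1^\flat$ there. Therefore the chart for $H^\flat$ given by Lemma \ref{versal} sends $z$ to $0$.
Extend its coordinates from $Y_j$ to $T$, and let $y_1,\ldots,y_j$ be successive equations of
$Y_1,\ldots,Y_j$.
\end{proof}

The next lemma will be used to change the characteristic.

\begin{Lemma}\label{transfer}
Let $\pi:\wt\cV\to\cV$ be a morphism of flat projective $\F[[s]]$-schemes which is an isomorphism on
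generic fibres. Suppose that $\wt\cV$ is connected and strictly semistable of relative dimension
$d$, and that some $\pi$-ample divisor is supported on its special fibre. Then there is an integer
$M\geq2$ with the following property.

Let $R$ be a complete discrete valuation ring with uniformizer $\varpi$ and residue field $\F$. Let
$\cX$ be a flat projective $R$-scheme whose generic fibre has pure dimension $d$. If
$\cX/\varpi^M\cong\cV/s^M$, with $\varpi$ corresponding to $s$, then the generic fibre of $\cX$ has a
strictly semistable model with the same special fibre as $\wt\cV$.
\end{Lemma}

\begin{proof}
Push forward a large multiple of the ample divisor and multiply by a power of $s$. This exhibits
$\pi$ as the blow-up of an ideal $\cI$ which contains some power $s^m$. Let the kernel of
${\rm Sym}(\cI)\to\bigoplus_i\cI^i$ be generated in degrees $\leq i_0$, with $i_0\geq 1$, and put
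$M=mi_0+2$. Let $\cJ\subset\cO_\cX$ be the ideal which contains $\varpi^m$ and corresponds to $\cI$,
and let $\wt\cX$ be its blow-up. For $i\leq i_0$ the quotient $\cI^i/s^2\cI^i$ can be computed on
$\cV/s^M$, so it agrees with $\cJ^i/\varpi^2\cJ^i$. We obtain a surjection of graded algebras
$$\bigoplus_i\cI^i/s^2\cI^i\longrightarrow\bigoplus_i\cJ^i/\varpi^2\cJ^i$$
and hence a closed immersion $\wt\cX/\varpi^2\hookrightarrow\wt\cV/s^2$.

Let $x$ be a closed point of $\wt\cX$. Its local ring has dimension $d+1$ by flatness. Its cotangent
space is a quotient of that of $\wt\cV$ at $x$, which also has dimension $d+1$. So $\wt\cX$ is
regular at $x$ and the two cotangent spaces agree. Write $s=x_1\cdots x_k$ on $\wt\cV$, where the
$x_i$ belong to a regular system of parameters. Their images lift to elements $x'_i$ of a regular
system of parameters on $\wt\cX$, and $x_1'\cdots x'_k\equiv\varpi$ modulo $\varpi^2$. Thus $\wt\cX$
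is strictly semistable. Moreover, the closed immersion of special fibres induces isomorphisms of
completed local rings, so it is also open. It is an isomorphism because $\wt\cV$ is connected.
\end{proof}

\section{The supersingular locus as a complete intersection}

From now on $n=2d+1$ and $p>n$. Let $E$ be an imaginary quadratic field in which $p$ is inert.
Choose a central division algebra $B$ of degree $n$ over $E$ with a positive involution of the
second kind, and a skew-hermitian form on the $B$-module $B$ whose unitary group has signature
$(1,n-1)$, cf.\ \cite[\S I.7]{HT}. The algebra $B$ splits at $p$. As $n$ is odd, we may scale the
form so that there is a self-dual lattice at $p$. For small level $K^p$ away from $p$, the
associated moduli space of polarized abelian schemes of dimension $n^2$ is smooth and projective of
relative dimension $2d$ over $O_{E,(p)}$ \cite[\S5]{Ko}. Let $\cS$ be a connected component of its
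base change to the strict henselization $O\subset W$ of $\Z_{(p)}$. We denote by $S$ the special
fibre of $\cS$ and by $\cA$ the universal abelian scheme.

We use the following results on the special fibre of the moduli space.

\begin{itemize}
\item[(a)] There is exactly one Ekedahl--Oort stratum of each dimension $0,\ldots,2d$. The
supersingular locus is the union of those of dimension $\leq d$, and it has pure dimension $d$
\cite{BW,VW}.
\item[(b)] The reduced locus $\mathcal N$ of the height zero part of the supersingular
Rapoport--Zink space is connected. It is the union of smooth projective irreducible varieties
$\mathcal N_\Lambda$ of dimensions $0,\ldots,d$, which are indexed equivariantly by the vertices
$\Lambda$ of $\Delta$. They are the non-empty intersections of irreducible components of
$\mathcal N$. A set of vertices is a simplex if and only if the corresponding $\mathcal N_\Lambda$
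form a chain \cite{V,VW}.
\item[(c)] Every connected component of the supersingular locus is a quotient
$\Gamma\backslash\mathcal N$, where $\Gamma\subset{\rm SU}_n(\Q_p)$ is a cocompact congruence lattice
coming from a definite inner form of the unitary group \cite[Thm.\ 6.30]{RZ}, \cite{VW}.
\end{itemize}

We take $K^p$ so small that every non-trivial element of $\Gamma$ moves every vertex of $\Delta$ by
at least $5$ edges. Then the $\mathcal N_\Lambda$ embed into $\Gamma\backslash\mathcal N$. Their
images $Z_\Lambda$ are the non-empty intersections of its irreducible components. We call them the
\emph{strata}, and we write $\Lambda<\Lambda'$ if $Z_\Lambda\subsetneq Z_{\Lambda'}$. The complex of
chains of strata is $\Gamma\backslash\Delta$. Let $Z_\Lambda^\circ$ be the complement in $Z_\Lambda$
of all smaller strata.

By Morita equivalence $H^1_{dR}(\cA/\cS)=(H\oplus H^\vee)^{\oplus n}$, where $H$ has rank $n$ and the
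Hodge filtration is given by a line subbundle $L\subset H$ and by $(H/L)^\vee\subset H^\vee$. On $S$
the Verschiebung is a horizontal surjection $H\to((H/L)^{(p)})^\vee$, and the Frobenius identifies
its kernel $C$ with $L^{-p}$. The Kodaira--Spencer map ${\rm Tan}_S\to\mathcal Hom(L,H/L)$ is an
isomorphism. So we have a unitary datum of rank $n$ on $S$, and (\ref{hasse}) becomes
$$f_h\in H^0(Y_{h-1},L^{w_h}),\qquad w_h=p^{2h}-1,\qquad h=1,\ldots,d .$$
By Lemmas \ref{cone} and \ref{versal}, each $Y_h$ is a Cartier divisor in $Y_{h-1}$. Taking
determinants in $H/C\cong((H/L)^{(p)})^\vee$ shows that $(\det H)^{p+1}$ is trivial on $S$. Hence
the Hodge line bundle of $\cA$ and the canonical bundle of $S$ satisfy
\begin{equation}\label{numerical}
\det\omega_\cA\equiv L^{2n},\qquad\omega_S\equiv L^n .
\end{equation}
In particular $L$ is ample.

\begin{Lemma}
The set $Z=Y_d$ is the supersingular locus of $S$, and it is connected.
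\end{Lemma}

\begin{proof}
Each $Y_h$ is an ample divisor in the Cohen--Macaulay scheme $Y_{h-1}$ of dimension $\geq2$. So $Y_d$
is non-empty and connected of pure dimension $d$. Whether a point lies in $Y_d$ depends only on its
Ekedahl--Oort stratum. By (a), the set $Y_d$ is therefore supersingular and contains the part in $S$
of the $d$-dimensional Ekedahl--Oort stratum. The latter is dense in the supersingular locus.
\end{proof}

\begin{Proposition}\label{lifting}
If $K^p$ is small enough, then the following holds.

i) The Hasse invariant $f_h$ extends to a section of $L^{w_h}$ on $S$.

ii) There are sections $g_h\in H^0(S,L^{w_h})$ such that for every stratum $Z_\Lambda$ and every
$J\subset\{1,\ldots,d\}$ the zero scheme of $(g_h)_{h\in J}$ in $Z_\Lambda$ is empty or smooth of pure
codimension $\#J$.

iii) Every section of $L^{w_h}$ on $S$ lifts to $\cS$.
\end{Proposition}

\begin{proof}
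Since $S$ lifts to $W$ and $\dim S<p$, Kodaira vanishing holds on $S$ \cite[Cor.\ 2.8]{DI}. By
(\ref{numerical}) we get
\begin{equation}\label{kodaira}
H^i(S,F)=0\quad\text{for }i>0,\text{ if }F\equiv L^m\text{ and }m>n.
\end{equation}
This gives iii). The exact sequences
$$0\to L^{m-w_h}|_{Y_{h-1}}\to L^m|_{Y_{h-1}}\to L^m|_{Y_h}\to0$$
show by induction on $h$ that for $m>n+w_1+\cdots+w_h$ the sheaf $L^m|_{Y_h}$ has no higher cohomology
and the map $H^0(S,L^m)\to H^0(Y_h,L^m)$ is surjective. The integer $m=w_{h+1}$ satisfies this
inequality, and i) follows.

For ii) we use theta constants. Let $\mathcal L$ be the fourth power of the pull-back of the
Poincar\'e bundle along the graph of the polarization. It is totally symmetric, and its type is
divisible by $8$ and prime to $p$. For small $K^p$ it has a symmetric theta structure over $S$. By
\cite[\S6]{M1} the theta constants embed the moduli space of abelian varieties with such a structure
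into a projective space. The map from $S$ to this moduli space is unramified, by the Kodaira--Spencer
isomorphism. So the pull-back $A$ of $\cO(1)$ is globally generated and its sections separate tangent
vectors. By \cite[Thm.\ I.5.1]{FC} we have $A^2\equiv\det\omega_\cA$, hence $A\equiv L^n$.

As $p\geq n+2$, we have $w_h>n^2+n$. Then (\ref{kodaira}) gives
$H^i(S,L^{w_h}\otimes A^{-1-i})=0$ for $1\leq i\leq 2d$. By Castelnuovo--Mumford regularity
$L^{w_h}\otimes A^{-1}$ is globally generated. Thus $L^{w_h}$ defines an unramified morphism to a
projective space. Now choose $g_1,\ldots,g_d$ successively by Bertini's theorem for unramified
morphisms \cite[Thm.\ 6.3]{J}.
\end{proof}

We fix such sections $g_h$, and extensions of the $f_h$ which we denote by the same letters.

Blow up in $S$ the strata of dimension $0$, then the strict transforms of those of dimension $1$, and
so on up to dimension $d-1$. Let $\wt S$ be the result, $D_\Lambda\subset\wt S$ the exceptional
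divisor attached to $Z_\Lambda$, and $\wt Y_h$ the strict transform of $Y_h$. A \emph{chain} will mean
a chain $c=(\Lambda_1<\cdots<\Lambda_k)$ of strata of dimension $<d$. Put $D_c=\bigcap_iD_{\Lambda_i}$,
and let $D_c^\circ$ be the complement in $D_c$ of all other $D_\Lambda$. For the empty chain
$D_c=\wt S$. If $\dim Z_\Lambda=j<d$, we set
$$m_{\Lambda h}=\begin{cases}1&\text{if }h\leq j,\\ 1+p^{2(h-j)-1}&\text{if }h>j.\end{cases}$$
This is the degree of the polynomial $\psi_h$ in (\ref{psi}). It is prime to $p$ and non-decreasing
in $h$. Let $\mu_h$ denote a local equation of the divisor $\sum_\Lambda m_{\Lambda h}D_\Lambda$.

\begin{Proposition}\label{blowup}
i) The variety $\wt S$ is smooth. The divisor $\sum D_\Lambda$ has strict normal crossings, and the
non-empty intersections of its components are the $D_c$. Each $\wt Y_h$ is smooth of codimension $h$
and transversal to all $D_c$.

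ii) Locally for the smooth topology around any point above $Z$, the sequence $(f_h)$ is equivalent to
a sequence $(\mu_hu_h)$ such that $\wt Y_h$ is defined by $u_1,\ldots,u_h$ for every $h$.

iii) For $c=(\Lambda_1<\cdots<\Lambda_k)$ non-empty, the map
$\wt Y_h\cap D_c^\circ\to Z^\circ_{\Lambda_1}$ is smooth and surjective. Its fibres are irreducible if
$0\leq h<d$.

iv) For every chain $c$, the connected components of $\wt Y_d\cap D_c^\circ$ are its intersections with
the strict transforms of the $d$-dimensional strata which contain all members of $c$.
\end{Proposition}

\begin{proof}
Away from $Z$ the $Y_h$ are smooth by Lemma \ref{cone} ii). At a point of $Z$ we use Proposition
\ref{normalform}. The regular sequences $(f_h)$ and $(\psi_h)$ define the same flag of subschemes, so
they are equivalent. The strata are the intersections of the components of $Z$, and these components
are smooth. In the chart, the strata through the point are therefore the preimages of the subspaces
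$0\times U$ with $U\subset\A^{2d-2j}$ isotropic. The stratum attached to $U$ has dimension $j+\dim U$.

We claim that at every stage of the blow-up, every point of the strict transform of $Z$ has a smooth
neighbourhood with a smooth map
\begin{equation}\label{chart}
(x,y,v)\quad\text{to}\quad\A^k\times\A^j\times\A^{2d-2j},
\end{equation}
sending it to $0$, with the following properties. The strata of dimension $j$ have not yet been blown
up. The coordinates $x$ define the exceptional divisors through the point. The strict transforms of
the strata are given by $(y,v)\in 0\times U$. Finally, $(f_h)$ is equivalent to $(\nu_h\psi_h)$, where
$\nu_h$ is the monomial in $x$ with exponents $m_{\Lambda h}$.

This holds at the start. When the strata of dimension $j<d$ are blown up, the centre in (\ref{chart})
is $y=v=0$. The blow-up is covered smoothly by the chart $(y,v)=x'w$, where $x'\in\A^1$ and
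$w\in(\A^j\times\A^{2d-2j})\setminus\{0\}$. There the sequence becomes
$(\nu_h\,x'^{\,\deg\psi_h}\,\psi_h(w))$. If some $\psi_h(w)$ is non-zero at the point under
consideration, then no later centre passes through it, and i) and ii) hold there with $u_h=\psi_h(w)$,
by Lemma \ref{cone} ii). Otherwise the point is $w=(0,v_0)$ with $v_0\neq0$, and we apply Proposition
\ref{normalform} to the standard datum on $\A^{2d-2j}$ at $v_0$. It shows that $(\psi_h(w))$ is
equivalent to a sequence (\ref{psi}) with a larger value of $j$. This equivalence persists after
multiplication by the monomials, since each of them divides the next one. The claim follows. At the
end only charts with $j=d$ remain, and there $u_h=y_h$. This proves i) and ii).

For iii) and iv) let $j=\dim Z_{\Lambda_k}$ and $c'=(\Lambda_1<\cdots<\Lambda_{k-1})$. Consider the
stage just before the strata of dimension $j$ are blown up. Let $Q_c$ be the set of points of the
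strict transform of $Z_{\Lambda_k}$ which lie on the exceptional divisors indexed by $c'$ and on no
others. Then $D_c^\circ$ is open in the projectivized normal bundle of the centre over $Q_c$. In the
chart (\ref{chart}) it is a product, with fibre
$$\P(\A^j\times\A^{2d-2j})\setminus\bigcup_{\dim U<d-j}\P(U).$$
In this fibre $\wt Y_h$ is the zero set of $\psi_1,\ldots,\psi_h$. By Lemma \ref{cone} it is non-empty
and irreducible for $h<d$. For $h=d$ it is the disjoint union of dense open subsets of the $\P(U)$ with
$U$ maximal. The same description, applied to $c'$, shows for $k\geq2$ that $Q_c\to Q_{c'}$ is smooth
and that its fibres are dense open subsets of a projective space $\P(U)$. For $k=1$ we have
$Q_c=Z^\circ_{\Lambda_1}$. This gives iii) and iv), the case of the empty chain being clear.
\end{proof}

\section{The proof of the main theorem}

Put $e_h=d+1-h$. We first study in equal characteristic the equations
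\begin{equation}\label{family}
f_h=t^{e_h}g_h,\qquad h=1,\ldots,d .
\end{equation}
For an integer $N\geq1$ and $t=s^N$, let $\cV\subset S\times{\rm Spec}\,\F[[s]]$ be the subscheme which
they define. Its special fibre is $Y_d$. It is flat over $\F[[s]]$, since $(f_h)$ is a regular sequence.
By Proposition \ref{lifting} ii),
\begin{equation}\label{nozero}
g_1,\ldots,g_d\text{ have no common zero on a stratum of dimension }<d .
\end{equation}
So the generic fibre of $\cV$ avoids the centres of the blow-ups. We may regard it as a subscheme of
the generic fibre of $\wt S\times{\rm Spec}\,\F[[s]]$ which is disjoint from all $D_\Lambda$.

Let $\Sigma$ be the cone complex of the divisor $\sum D_\Lambda$. It is glued from the cones
$\R_{\geq0}^c$, one for each chain $c$. On $\Sigma$ we have the functions
$$m_h(a)=\sum_\Lambda m_{\Lambda h}a_\Lambda,\qquad m_1\leq m_2\leq\cdots\leq m_d .$$
Note that $m_h(a)-e_h$ is strictly increasing in $h$. Consider the compact polyhedral complex
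$$P=\{a\in\Sigma\mid m_1(a)\leq e_1\},$$
subdivided by the hypersurfaces $m_h=e_h$. By the theorem of Knudsen, Mumford and Waterman
\cite[Ch.\ III, Thm.\ 4.1]{KKMS}, there is an $N$ such that this subdivision has a projective
triangulation which is unimodular for the lattices $\frac1N\Z^c$. We fix $N$ and the triangulation.

The cone over it defines an open subset $\cT$ of a projective toroidal modification of
$\wt S\times{\rm Spec}\,\F[[s]]$ \cite[Ch.\ II]{KKMS}. The scheme $\cT$ is regular, and its special
fibre is a reduced divisor with strict normal crossings. The open strata $O_\sigma$ of this divisor are
indexed by the simplices $\sigma$ of $P$. If the interior of $\sigma$ lies in $\R^c_{>0}$, then
$O_\sigma$ is a torsor under a torus over $D_c^\circ$. The characters of this torus are the monomials
in $s$ and in the equations of the $D_\Lambda$, $\Lambda\in c$, whose valuation vanishes on $\sigma$.
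Here valuations are normalized by ${\rm val}(t)=1$. Let $\wt\cV$ be the closure in $\cT$ of the generic
fibre of $\cV$.

For $a\in P\cap\R^c_{>0}$ with $c=(\Lambda_1<\cdots<\Lambda_k)$ non-empty, we put
$$Z(a)=\{z\in Z_{\Lambda_1}\mid g_h(z)=0\text{ for all }h\text{ with }m_h(a)>e_h\}.$$
This is a smooth variety, possibly empty. Each of its components meets $Z_{\Lambda_1}^\circ$, for
dimension reasons.

\begin{Proposition}\label{semistable}
The scheme $\wt\cV$ is strictly semistable, and it carries a divisor supported on the special fibre
which is ample relative to $\cV$. Let $a$ be an interior point of a simplex $\sigma$, with
$a\in\R^c_{>0}$. Then the connected components of $\wt\cV\cap O_\sigma$ correspond bijectively

i) to the $d$-dimensional strata containing all members of $c$, if $m_d(a)<e_d$,

ii) to the connected components of $Z(a)$, via the projection to $S$, if $m_d(a)\geq e_d$.
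\end{Proposition}

\begin{proof}
In a chart as in Proposition \ref{blowup} ii), write $\mu_hu_h=\sum_{i\leq h}c_{hi}f_i$. The system
(\ref{family}) is equivalent to
\begin{equation}\label{monomial}
\mu_hu_h=t^{e_h}g_h',\qquad g'_h=\sum_{i\leq h}c_{hi}t^{e_i-e_h}g_i\equiv c_{hh}g_h\bmod t .
\end{equation}
Consider a point of the generic fibre of $\cV$ with values in a valued field, and let $a\in\Sigma$
record the valuations of the equations of the $D_\Lambda$ at it. If $m_1(a)>e_1$, then $m_h(a)>e_h$ for
all $h$. So all $g_h$ vanish at the specialization of the point, which contradicts (\ref{nozero}). Hence
$a\in P$. By the valuative criterion $\wt\cV$ is proper, and so it is projective. All our modifications
have relatively ample divisors supported on the toroidal boundary, and this boundary meets $\wt\cV$ only
in the special fibre.

Near $O_\sigma$, one of $\mu_h$ and $t^{e_h}$ divides the other, and we divide the $h$-th equation
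(\ref{monomial}) by it. Up to a unit in front of $g_h$, the restriction to $O_\sigma$ of the resulting
equation is
$$\begin{cases}u_h=0&\text{if }m_h(a)<e_h,\\ \chi u_h=g_h&\text{if }m_h(a)=e_h,\\
g_h=0&\text{if }m_h(a)>e_h.\end{cases}$$
Here $\chi=\mu_h/t^{e_h}$ is a character on the fibres of $O_\sigma\to D_c^\circ$. We show that these
$d$ equations define a smooth subscheme of codimension $d$ in $O_\sigma$, with the asserted set of
components. This suffices. For then the divided equations define a regular subscheme of $\cT$ which is
transversal to all strata. In particular it is flat over $\F[[s]]$, and so it equals $\wt\cV$.

If $m_d(a)<e_d$, the equations define the preimage of $\wt Y_d\cap D_c^\circ$, and we apply Proposition
\ref{blowup} i) and iv). From now on $m_d(a)\geq e_d$, so that $c$ is not empty.

Suppose that $m_h(a)<e_h$ and $m_{h+1}(a)>e_{h+1}$ for some $h<d$. Then the equations define the preimage
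of
$$\wt Y_h\cap D_c^\circ\cap\{g_{h+1}=\cdots=g_d=0\}.$$
By Proposition \ref{blowup} iii) this variety is smooth over $Z(a)\cap Z^\circ_{\Lambda_1}$ with
non-empty irreducible fibres, and it has codimension $d$ in $D_c^\circ$.

It remains to treat the case that $m_h(a)=e_h$ for some $h$. In the same way
$$T=\wt Y_{h-1}\cap D^\circ_c\cap\{g_{h+1}=\cdots=g_d=0\}$$
is smooth of codimension $d-1$ in $D_c^\circ$, and its components correspond to those of $Z(a)$. On
$\wt Y_{h-1}$ the function $u=f_h/\mu_h$ is a local equation of $\wt Y_h$. We have to consider the
hypersurface $\chi u=g_h$ in the torus torsor over $T$. By Propositions \ref{lifting} ii) and
\ref{blowup} iii), the divisor $\{u=0\}$ of $T$ is smooth and meets every component of $T$, and $g_h$
cuts it transversally. So the hypersurface is smooth where $u=0$. The character $\chi$ is not divisible
by $p$, because the $m_{\Lambda h}$ are prime to $p$. So the hypersurface is also smooth where $u\neq0$.

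Finally, write $\chi=\chi_0^k$ with $\chi_0$ primitive. For dimension reasons the locus $u\neq 0$ is
dense in the hypersurface. Over each component of $T$, the hypersurface is therefore birational to the
product of a torus with the covering $\chi_0^k=g_h/u$. This covering is irreducible, since $g_h/u$ has a
simple pole along $\{u=0\}$.
\end{proof}

\begin{Proposition}\label{dual}
The dual complex $\mathcal K$ of $\wt\cV$ has a strong deformation retraction onto a subcomplex
homeomorphic to $\Gamma\backslash\Delta$.
\end{Proposition}

\begin{proof}
By Proposition \ref{semistable}, a point of $\mathcal K$ is a pair $(a,\xi)$ with $a\in P$. Here $\xi$ is
a $d$-dimensional stratum containing the chain of $a$ if $m_d(a)<e_d$, and it is a component of $Z(a)$
otherwise. The face maps are read off from the projection to $\wt S$. Let $a'$ lie in a face of the
simplex of $a$. If $m_d(a')<e_d$, then $\xi$ is unchanged. If $m_d(a')=e_d$, then $Z(a')$ is a stratum, so
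that there is only one point above $a'$. If $m_d(a')>e_d$, then $Z(a)\subset Z(a')$, and $\xi$ is replaced
by the component of $Z(a')$ which contains it.

Let $\mathcal K_0$ be the part of $\mathcal K$ on which $m_d\leq e_d$. Its part with $m_d=e_d$ is
homeomorphic to the complex of chains of strata of dimension $<d$. To obtain $\mathcal K_0$, one attaches
for each $d$-dimensional stratum $Z_\Lambda$ the cone over the subcomplex of chains below $\Lambda$, with
apex above $0\in P$. So $\mathcal K_0$ is homeomorphic to the complex of all chains of strata, which is
$\Gamma\backslash\Delta$.

Now let $m_d(a)\geq e_d$ and $e_d/m_d(a)\leq\rho\leq1$. The point $\rho a$ lies in $P$ and has the same
chain as $a$, and $Z(a)\subset Z(\rho a)$. Let $\xi_\rho$ be the component of $Z(\rho a)$ which contains
$\xi$. Like the face maps, the rule $(a,\xi,\rho)\mapsto(\rho a,\xi_\rho)$ is defined by inclusion of
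components. Hence it commutes with them and is continuous. Letting $\rho$ decrease from $1$ to $e_d/m_d(a)$
retracts $\mathcal K$ onto $\mathcal K_0$.
\end{proof}

\begin{proof}[Proof of the Theorem]
By Proposition \ref{dual} the scheme $\wt\cV$ is connected. So Lemma \ref{transfer} applies to
$\wt\cV\to\cV$ and provides an integer $M$. Let
$$R=W[\varpi]/(\varpi^M-p),\qquad\text{so that}\qquad R/\varpi^M=\F[\varpi]/\varpi^M .$$
By Proposition \ref{lifting} iii) we can lift $f_h$ and $g_h$ to sections $F_h$ and $G_h$ of $L^{w_h}$ on
$\cS$. Define $\cX\subset\cS_R$ by the equations
$$F_h=\varpi^{Ne_h}G_h,\qquad h=1,\ldots,d .$$
Their reductions modulo $\varpi$ form a regular sequence. Hence $\cX$ is flat over $R$, and it is a complete
intersection of relative dimension $d$. Clearly $\cX/\varpi^M\cong\cV/s^M$. By Lemma \ref{transfer}, the
generic fibre of $\cX$ has a strictly semistable model with dual complex $\mathcal K$. In particular it is
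smooth and geometrically connected.

The elements of $O[\varpi]$ are algebraic numbers. So this generic fibre comes from a variety $X$ over a
number field contained in $\C_p$, and we may view $X$ over the completion of that field. The special fibre
of $\cX$ is the supersingular locus. This proves ii).

By Berkovich \cite[Thm.\ 5.2]{Be}, the analytic space over $\C_p$ of a variety with a strictly semistable
model over $R$ has a strong deformation retraction onto a subspace homeomorphic to the dual complex of the
model. Together with Proposition \ref{dual} this gives i).
\end{proof}

\begin{Remark}
The construction applies to every $E$ and $B$ as above and to every sufficiently small level $K^p$. Part i)
also holds for all subgroups of finite index in $\Gamma$, since a finite topological covering of
$X^\an_{\C_p}$ is finite \'etale and hence algebraic.
\end{Remark}

\begin{Remark}
Over $\C$ the variety $X$ is an ample complete intersection in a compact quotient of the $2d$-dimensional
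ball. So its cotangent bundle is ample, and by the Lefschetz theorem the fundamental group of $X(\C)$ is a
lattice in the rank one group ${\rm PU}(2d,1)$. At a place above $p$, the same variety has as topological
fundamental group a lattice in a group of rank $d$.
\end{Remark}

\end{document}
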